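\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\dv}{\preceq}

\title{The Diophantine Problem for Finitely Presented Virtually Soluble Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

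\begin{document}
\maketitle

\begin{abstract}
We prove that if the solvability of finite systems of equations is decidable in a finitely presented virtually soluble group, then the group is virtually metabelian and has finite Pr\"ufer rank. Thus the analogue of Hilbert's Tenth Problem has a negative solution in all other finitely presented virtually soluble groups, whatever their derived length. This was known for virtually polycyclic groups, through work of Garreta, Miasnikov and Ovchinnikov. We assume nothing about rank, linearity or residual finiteness.
\end{abstract}

\section{Introduction}

The \emph{Diophantine Problem} for a finitely generated group $G$ asks for an algorithm which decides whether a finite system of equations with coefficients in $G$ has a solution in $G$. The Word Problem is the case without unknowns, and the Conjugacy Problem is the case of the single equation $x^{-1}gx=h$. For finitely presented virtually soluble groups of finite Pr\"ufer rank both cases are now known to be decidable, the second by a recent theorem of Brescia, Ingrosso and Trombetti \cite{BIT}. This leads to the question of which soluble groups admit an algorithm for all systems.

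The corresponding question for first-order sentences has a complete answer. By results of Ershov and Noskov \cite{Noskov}, a finitely generated virtually soluble group has decidable elementary theory exactly when it is virtually abelian. Much less is known about equations. Roman'kov \cite{Romankov} proved undecidability for non-abelian free metabelian groups, and Duchin, Liang and Shapiro \cite{DLS} for non-abelian free nilpotent groups. Dong \cite{Dong} treated $\Z\wr\Z$, and further wreath products are studied in \cite{KM,CM}. The closest predecessor of our work is that of Garreta, Miasnikov and Ovchinnikov \cite{GMO}. Besides dealing with free soluble groups, they interpret a ring of algebraic integers by equations in every virtually polycyclic group which is not virtually metabelian. Hilbert's Tenth Problem is undecidable over all such rings \cite{KP,ABHS}, so a virtually polycyclic group with decidable Diophantine Problem is virtually metabelian.

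Finitely presented soluble groups can be very far from polycyclic: they may have infinite rank, need not be residually finite, and have no known structure theory. Nevertheless the same conclusion holds for all of them, and finite rank turns out to be a consequence of decidability.

\begin{maintheorem}
Let $G$ be a finitely presented virtually soluble group with decidable Diophantine Problem. Then $G$ is virtually metabelian and has finite Pr\"ufer rank. In particular, $G$ is residually finite and linear over $\Q$.
\end{maintheorem}

We do not claim a classification. One may expect the conclusion ``virtually abelian'', and the theorem reduces this expectation to metabelian groups of rational matrices. Among these remain the groups $\OO\rtimes\OO^\times$, with $\OO$ the ring of integers of a real quadratic field, which are singled out in \cite{GMO} and which we do not settle.

\smallskip

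The basic obstacle is that undecidability does not automatically pass from a quotient $G/R$ to $G$, because $R$ need not be definable by equations. We overcome it in two ways. First, we show that, in soluble groups of any derived length, enough normal subgroups with quotient of finite rank are definable up to a fixed power. Secondly, for quotients of infinite rank we define no kernel at all. We use instead systems whose intended solutions can be written down in $G$ itself, while the quotient serves only to exclude unintended ones. This forces all metabelian images to have finite rank. A minimal counterexample to the theorem is then abelian-by-(finite rank). The ascending HNN decompositions of Bieri and Strebel show that its abelian normal subgroup is generically free over a group ring, and divisibility in that ring yields multiplication of integers.

Several ingredients are classical. Proposition~\ref{prop:definable} develops the width arguments of Stroud and Rhemtulla (see \cite{Segal}), and Proposition~\ref{prop:nilpotent} uses rings of scalars as in \cite{GMO}. Recovering multiplication from divisibility and a set of powers follows J.~Robinson, Denef \cite{Denef} and Pheidas \cite{Pheidas}; Lemma~\ref{lem:divisibility} is in the spirit of \cite{CRMR}. The congruence in Lemma~\ref{lem:BS} imitates the known olympiad argument that $2^m-1$ divides some $x^2+9$ only if $m$ is a power of $2$. Our treatment of invariant prime ideals follows Bergman \cite{Bergman}, and generic freeness goes back to P.~Hall \cite{Hall}.

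\smallskip

The paper is arranged as follows. Section~\ref{sec:2} states the results which we quote. Section~\ref{sec:3} shows how to work with equations in quotients of finite rank. Section~\ref{sec:4} treats such quotients and proves three criteria for undecidability. Section~\ref{sec:5} deals with affine groups over function fields, and hence with metabelian images of infinite rank. Section~\ref{sec:6} determines the structure of a minimal counterexample, and Section~\ref{sec:7} completes the proof.

\section{Preliminaries}\label{sec:2}

Throughout, $G$ is a finitely generated virtually soluble group. A \emph{virtual image} of $G$ is a homomorphic image of a subgroup of finite index. ``Finite rank'' means finite Pr\"ufer rank. We put $a^b=b^{-1}ab$ and $[a,b]=a^{-1}a^b$, and we write abelian normal subgroups as right modules. A \emph{lattice} in a torsion-free abelian group of finite rank is a finitely generated subgroup of full rank. For an abelian group $Y$ and a prime $\ell$, put $Y_\ell=Y\otimes\Z_\ell$.

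\begin{theorem}\label{thm:minimax}
Let $H$ be a finitely generated virtually soluble group of finite rank.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $H$ is minimax and virtually nilpotent-by-abelian.
\item The finite residual of $H$ is a direct product of finitely many quasicyclic groups, and the quotient by it is virtually torsion-free and linear over $\Q$.
\item Every word has finite width in $H$.
\end{enumerate}
\end{theorem}

For (i) and (ii) see \cite{LR} and \cite[Section~1]{KL}; part (iii) is \cite[Theorem~2.6.1]{Segal}. We also use Hall's theorems that finitely generated metabelian groups are residually finite and satisfy the maximal condition on normal subgroups. Finite presentability enters only through the following results of Bieri and Strebel \cite{BS80,BS78}.

\begin{theorem}\label{thm:BS}
Let $G$ be finitely presented, and let $H$ be a virtual image of $G$.
\begin{enumerate}[label=\textup{(\roman*)}]
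\item If $H$ is virtually metabelian, then it is finitely presented.
\item If $\chi:H\to\Z$ is onto, there are a finitely generated subgroup $X\leq\Ker\chi$ and $t\in H$ such that $\chi(t)=\pm1$, $X^t\leq X$, and every $g\in\Ker\chi$ satisfies $g^{t^j}\in X$ for all large $j$.
\end{enumerate}
\end{theorem}

We need a form of Hilbert's Tenth Problem which tolerates denominators.

\begin{lemma}\label{lem:H10}
Let $\OO$ be an order in a number field $K$, and let $N\geq1$. No algorithm accepts all polynomial systems over $\OO$ which are solvable in $\OO$ and rejects all those which are unsolvable in $\OO[1/N]$.
\end{lemma}

\begin{proof}
Fix distinct primes $\ell_1,\ell_2$ not dividing $N$. The equation $bz=(1+\ell_1y_1)(1+\ell_2y_2)$ is solvable in $\OO$ when $0\neq b\in\OO$, and is unsolvable in $\OO[1/N]$ when $b=0$. So we may use auxiliary unknowns ranging over $K$, written as fractions. Choose $c\geq1$ with $c\OO_K\subseteq\OO$. Given a system over $\OO_K$, write each unknown as $x/c$ and require it to be integral at the primes dividing $cN$. This requirement is Diophantine over $K$ (see \cite[Chapter~4]{Shl}). The new system is solvable in $\OO$ if the old one is solvable in $\OO_K$, and is unsolvable in $\OO[1/N]$ otherwise. But solvability in $\OO_K$ is undecidable, by Matiyasevich's theorem for $K=\Q$ and by \cite{KP,ABHS} in general.
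\end{proof}

Accordingly, each of our encodings needs two verifications. \emph{Completeness} means that the intended values satisfy the conditions imposed. \emph{Soundness} means that arbitrary values satisfying them have the stated, possibly weaker, property.

\section{Diophantine subgroups and interpreted quotients}\label{sec:3}

The main result of this section is Proposition~\ref{prop:definable}, which produces subgroups definable up to a fixed power. Proposition~\ref{prop:interpreted} and Lemma~\ref{lem:multiples} put it in the form used later.

A subset of $G^k$ is \emph{Diophantine} if it is a projection of the solution set of a finite system of equations with coefficients in $G$.

\begin{definition}
A subgroup $L$ of $G$ is \emph{nearly Diophantine} if there are a Diophantine set $D\subseteq L$ and $e\geq1$ such that $x^e\in D$ for all $x\in L$. An ideal $J$ of a group ring $\Z G_1$ is \emph{admissible} if $\Z G_1/J$ is a non-zero commutative ring whose additive group is torsion-free of finite rank.
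\end{definition}

A normal subgroup of finite index $n$ is nearly Diophantine, with $D$ the set of $n$-th powers in $G$. Finite intersections of admissible ideals are admissible. An admissible ideal need not be finitely generated as a left ideal, but the following substitute holds.

\begin{lemma}\label{lem:ideal}
Let $G_1$ be a finitely generated group and $J$ an admissible ideal of $\Z G_1$. There are $t\in G_1$ and a finitely generated left ideal $I\subseteq J$ such that every finite subset of $J$ lies in $It^{j}+I+It^{-j}$ for some $j$.
\end{lemma}

\begin{proof}
Put $\OO=\Z G_1/J$. As $\ell$ runs over the primes and $\sigma$ over the ring homomorphisms $\OO\to\overline{\Q}_\ell$, only finitely many of the homomorphisms $g\mapsto v_\ell(\sigma(g))$ are non-zero. Choose $t$ outside the kernels of all the non-zero ones, and let $\mathcal T$ be the image of $\Z\langle t\rangle$ in $\OO$. For each $\ell$, write $1=e_++e_0+e_-$ for the idempotents of $\mathcal T\otimes\Q_\ell$ on which the eigenvalues of $t$ have positive, zero and negative valuation. Then
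\begin{equation}\label{eq:contract}
e_+t^j\to0,\qquad e_-t^{-j}\to0\qquad(j\to\infty).
\end{equation}
So $e_\pm$, and hence $e_0$, lie in the open subring $\mathcal T_\ell$. By the choice of $t$, the ring $\OO_\ell e_0$ is generated by finitely many elements integral over $\Z_\ell$, and so it is a finitely generated $\Z_\ell$-module. Any lattice of $\OO$ has the same $\ell$-completion as $\OO$ for almost all $\ell$. Hence there is a lattice $\Lambda\ni1$ of $\OO$ with $\OO_\ell e_0\subseteq\Lambda_\ell$ for every $\ell$.

Fix an additive section $\omega:\Lambda\to\Z G_1$ and a finite symmetric generating set of $G_1$. Let $I$ be generated by the following elements of $J$:
\begin{itemize}
\item $g\omega(y)-\omega(gy)$, for each generator $g$ and each $y$ in a basis of $\Lambda\cap g^{-1}\Lambda$;
\item $\omega(y)-\widetilde y$, for $y$ in a basis of $\Lambda\cap\mathcal T$, where $\widetilde y\in\Z\langle t\rangle$ lifts $y$;
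\item finitely many generators of the ideal $J\cap\Z\langle t\rangle$ of $\Z\langle t\rangle$.
\end{itemize}
Let $F\subseteq J$ be finite and supported in a ball $B$ of $G_1$. The group $Y=\{y\in\Lambda\cap\mathcal T:By\subseteq\Lambda\}$ is a lattice of $\mathcal T$. By induction on length, $g\omega(y)\equiv\omega(gy)\pmod I$ for $g\in B$ and $y\in Y$. Therefore $F\widetilde y\subseteq I$ for every lift $\widetilde y\in\Z\langle t\rangle$ of an element of $Y$.

It remains to show that $1\in Yt^j+Y+Yt^{-j}$ for some $j$, and this may be checked at each prime. For almost all $\ell$ we have $1\in Y_\ell$. For the others, $e_0\in Y_\ell$ by the choice of $\Lambda$, while $e_\pm\in Y_\ell t^{\mp j}$ for all large $j$ by \eqref{eq:contract}.
\end{proof}

If $L\trianglelefteq G_1$ and $J$ is an ideal of $\Z G_1$, define $L^J$ by $L^J/L'=(L/L')J$. For $\theta=\sum n_ig_i\in\Z G_1$ put $x^\theta=\prod(x^{n_i})^{g_i}$, in some fixed order.

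\begin{proposition}\label{prop:definable}
Let $G_1$ be a soluble normal subgroup of finite index in $G$, and let $L\leq G_1$ be normal and nearly Diophantine in $G$. If $J$ is a $G$-invariant admissible ideal of $\Z G_1$ containing $L-1$, then $L^J$ is nearly Diophantine. In particular, $G_1'$ is nearly Diophantine.
\end{proposition}

\begin{proof}
Let $D$ and $e$ be as in the definition for $L$. Take $t$ and a finite generating set $\Theta$ of $I$ from Lemma~\ref{lem:ideal}. For any $\Z G_1$-module $B$, each element of $BJ$ has the form
\begin{equation}\label{eq:bounded}
\sum_{\theta\in\Theta}\ \sum_{i=-1}^{1}b_{\theta,i}\,\theta\,t^{ij}\qquad(b_{\theta,i}\in B,\ j\in\Z).
\end{equation}
Choose a Diophantine subset $\Sigma$ of $L^J$ which is closed under conjugation and contains $1$, $[x,y]$ and $x^\theta$ for all $x,y\in D$ and $\theta\in\Theta$; a product of finitely many sets of conjugates will do. Write $\Sigma^k$ for the set of products of $k$ elements of $\Sigma$. Consider the finite series
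\[
L^J\geq L'\geq(L')^J\geq L''\geq(L'')^J\geq\ldots\geq1.
\]
We show that, for consecutive terms $K\geq K_1$, there are $m$ and $k$ with $x^m\in\Sigma^kK_1$ for all $x\in K$. Since $(\sigma y)^{m'}\in\Sigma^{km'}y^{m'}$ for $\sigma\in\Sigma^k$, the result then follows by induction along the series.

Let $M$ be a term of the derived series of $L$. For the factor $M^J/M'$, multiply \eqref{eq:bounded} by $e$, with $B=M/M'$.

For the factor $Z=M'/(M')^J$, work modulo $(M')^J$. Then $Z$ is central in $M$, because $L-1\subseteq J$. Form the Baer sum of $M$ and its opposite group:
\[
B=\{(x,y)\in M\times M^{\mathrm{op}}:xZ=yZ\}\big/\{(z,z^{-1}):z\in Z\}.
\]
Commutators in $M$ and in $M^{\mathrm{op}}$ are mutually inverse, so $B$ is abelian, and it is a $\Z G_1$-module. The map $\tau:B\to M$ given by $\tau(x,y)=xy$ is $G_1$-equivariant. For $\alpha=(x,y)$ and $\beta\in B$ we have
\begin{equation}\label{eq:tau}
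\tau(n\alpha)=\tau(\alpha)^n,\qquad
\tau(\alpha+\beta)=\tau(\alpha)\tau(\beta)[\tau(\beta),y].
\end{equation}
If $\alpha,\beta\in eB$, the entries of this commutator may be taken to be $e$-th powers, so it lies in $\Sigma$. Now $(x,x)(g-1)=([x,g],[x,g])$ for $x,g\in M$. Hence $(z,z)\in BJ$ for every $z\in Z$. Write $(z,z)$ in the form \eqref{eq:bounded}, multiply by $e$ and apply $\tau$. By \eqref{eq:tau}, $z^{2e}$ is a product of a bounded number of elements of $\Sigma$, as required.

The last assertion is the case in which $L=G_1$ and $J$ is the augmentation ideal.
\end{proof}

\begin{proposition}\label{prop:interpreted}
Let $\rho_0$ be a homomorphism from a subgroup $G_0$ of finite index in $G$ onto a torsion-free metabelian group of finite rank. There are normal subgroups $R\leq G_*$ of $G$, with $G_*$ soluble and of finite index in $G_0$ and with $R\leq\Ker\rho_0$, such that\textup:
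\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Gamma=G_*/R$ is torsion-free metabelian of finite rank, and is abelian if the image of $\rho_0$ is\textup;
\item there are Diophantine sets $\mathcal D\subseteq G_*$ and $\mathcal E\subseteq G$ with $\mathcal DR=G_*$ and $\mathcal E\cap G_*=R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $G_1\leq G_0$ be soluble, normal and of finite index in $G$. If $\rho_0(G_1')=1$, put $R=G_1'$. Otherwise put $R=(G_1')^J$, where $J$ is the intersection of the $G$-conjugates of the annihilator of $\rho_0(G_1')$ in $\Z G_1$. By Proposition~\ref{prop:definable}, $R$ is nearly Diophantine, with data $D,e$ say. In the second case $G_1'/R$ is a finitely generated $\Z G_1/J$-module. So in both cases $G/R$ is virtually metabelian of finite rank, and hence virtually torsion-free. Choose $n$ such that $G_*=G^nR$ lies in $G_1$ and $G_*/R$ is torsion-free. Then $G_*$ has finite index. By Theorem~\ref{thm:minimax}(iii), we may take for $\mathcal D$ the set of products of a suitable fixed number of $n$-th powers. Finally, put $\mathcal E=\{g:g^e\in D\}$.
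\end{proof}

\begin{convention}\label{conv}
We call $\pi:G_*\to\Gamma$ an \emph{interpreted quotient}, and we fix $n\geq1$ such that all $n$-th powers lie in $G_*$. A relation on $\Gamma$ is \emph{expressible} if it is the image under $\pi$ of a Diophantine subset of $G^k$ contained in $G_*^k$. Using $\mathcal D$ and $\mathcal E$, any finite conjunction of equations over $\Gamma$ and of instances of finitely many fixed expressible relations can be translated effectively into an equivalent system over $G$.
\end{convention}

The next relation is the means by which we see below $R$.

\begin{lemma}\label{lem:multiples}
Let $\pi:G_*\to\Gamma$ be an interpreted quotient. Let $\rho$ be a homomorphism of $G_*$ such that $\rho(R)$ is abelian, and let $a\in\rho(R)$. There is an expressible relation $v\dv w$ on $\Gamma$ such that\textup:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $v\dv v^m$ for all $v\in\Gamma$ and $m\in\Z$\textup;
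\item if $v\dv w$, then $v$ and $w^n$ have commuting preimages in $G_*$, and
\[
a(w^n-1)\in\rho(R)(v-1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\widetilde a\in R$ lift $a$. Declare $v\dv w$ if there are $\widetilde v\in\mathcal D$ and $y,z\in G$ with
\[
\pi(\widetilde v)=v,\qquad \pi(y^n)=\pi(z^n)=w^n,\qquad
[\widetilde v,y^n]=[\widetilde v\widetilde a,z^n]=1.
\]
For (i), take $y=\widetilde v^{\,m}$ and $z=(\widetilde v\widetilde a)^m$. For (ii), write $\rho(z^n)=\rho(y^n)b$ with $b\in\rho(R)$. The two commutation relations give $a(w^n-1)=b(v-1)$.
\end{proof}

\section{Images of finite rank}\label{sec:4}

We first restrict the virtual images of finite rank. We then prove three criteria for undecidability, each of which concerns an interpreted quotient $\Gamma$.

\begin{proposition}\label{prop:nilpotent}
Suppose that $G$ has decidable Diophantine Problem, and let $H$ be a virtually torsion-free virtual image of finite rank. Then $H$ is virtually metabelian. If $H$ is virtually nilpotent, then it is virtually abelian.
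\end{proposition}

\begin{proof}
Suppose not. There is a soluble normal subgroup $G_1$ of finite index in $G$ such that, for $L_1=G_1$ or $L_1=G_1'$, the image of $L_1$ in $H$ is torsion-free, nilpotent and non-abelian. Take the annihilator in $\Z G_1$ of the first two factors of the isolated lower central series of this image, and let $J$ be the intersection of its $G$-conjugates. By Proposition~\ref{prop:definable}, the subgroups $L_1$, $L_2=L_1^J$ and $L_3=L_2^J$ are nearly Diophantine, with sets $D_i$ and a common exponent $e$. Commutation induces a non-zero alternating map from $(L_1/L_2)\otimes\Q$ to $(L_2/L_3)\otimes\Q$. Factoring out its radical gives a non-degenerate map $\beta$ on a finite-dimensional space $W\neq0$.

Let $x_1,\ldots,x_r\in L_1$ map to a basis of $W$, spanning a lattice $\Lambda$. As $L_1/L_2$ is a finitely generated $\Z G_1/J$-module, the image of $L_1$ lies in $\Lambda[1/N]$ for some multiple $N$ of $e$. Let $\mathcal S$ consist of the $\alpha\in\operatorname{End}W$ such that
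\begin{equation}\label{eq:scalars}
\beta(x_i\alpha,x_j)=\beta(x_i,x_j\alpha),\qquad
\sum c_{ij}\beta(x_i\alpha,x_j)=0,
\end{equation}
where $(c_{ij})$ runs over a basis of the integral relations among the $\beta(x_i,x_j)$. Equivalently, there is a linear map $\alpha'$ with $\beta(x\alpha,y)=\beta(x,y\alpha)=\beta(x,y)\alpha'$ for all $x,y$. By non-degeneracy, $\mathcal S$ is a commutative $\Q$-algebra. Let $\mathcal S_0$ be the order which preserves $\Lambda$.

We code $\alpha$ by a tuple $(y_i)\in D_1^r$, where $y_i$ maps to $e\,x_i\alpha$. Note that $\alpha_3=\alpha_1\alpha_2$ exactly when $\beta(x_i\alpha_3,x_j)=\beta(x_i\alpha_1,x_j\alpha_2)$ for all $i,j$. So this equality, the conditions \eqref{eq:scalars}, and the equality $\alpha_3=\alpha_1+\alpha_2$ all say that certain products $g$ of commutators vanish in $(L_2/L_3)\otimes\Q$. Replace each such statement by $g^{ee'}\in D_3$, where $e'$ is the order of the torsion subgroup of the finitely generated abelian group $\langle x_1,\ldots,x_r\rangle'L_3/L_3$. The new conditions imply the old ones, and every coded element lies in $\mathcal S_0[1/N]$. Conversely, elements of $\mathcal S_0$ are coded by $e$-th powers of elements of $\langle x_1,\ldots,x_r\rangle$, and for these codes the old conditions imply the new ones.

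Finally, let $\mathfrak m$ be a maximal ideal of $\mathcal S$. It is the annihilator of some $\alpha_0\in\mathcal S_0$, so vanishing in the number field $\mathcal S/\mathfrak m$ is expressed by $\alpha\alpha_0=0$. This contradicts Lemma~\ref{lem:H10} for the image of $\mathcal S_0$ in that field.
\end{proof}

\begin{lemma}\label{lem:collinear}
Let $V$ be an expressible abelian subgroup of $\Gamma$, and let $\sigma$ be a homomorphism from $V$ to a rational vector space whose image has rank at least $2$. Suppose that an expressible relation $C$ on $V$ holds for all pairs $(v,v^m)$, and that $C(v,w)$ and $\sigma(v)\neq0$ imply $\sigma(w)\in\Q\sigma(v)$. Then the Diophantine Problem of $G$ is undecidable.
\end{lemma}

\begin{proof}
Write $V$ additively and choose $e_1,e_2$ with independent images. Code an integer $m$ by $me_1$. If $C(e_1,x)$, then $\sigma(x)=\xi\sigma(e_1)$ with $\xi\in\Z[1/N]$, for a fixed $N$, because $V$ is minimax. For the product, require that some $y'$ satisfy
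\[
C(e_2,y'),\qquad C(e_1+e_2,\,y+y'),\qquad C(x+e_2,\,z+y').
\]
This holds when $x,y,z$ code $m,m',mm'$. Conversely, it implies that the coefficient of $z$ is the product of those of $x$ and $y$. Apply Lemma~\ref{lem:H10}.
\end{proof}

For the other two criteria, suppose that $\lambda:\Gamma\to\Q^\times$ has infinite image $U$, and that $\sigma:\Gamma'\to\Q$ is a non-zero homomorphism with $\sigma(v^g)=\sigma(v)\lambda(g)$. After rescaling, the image of $\sigma$ is $\OO=\Z[U]$. Let $\mathfrak n$ be the kernel of $\Z[\Gamma/\Gamma']\to\OO$. The subgroup $\Gamma'$ is expressible by Theorem~\ref{thm:minimax}(iii), and so is $\Gamma'\mathfrak n$, since $\mathfrak n$ is finitely generated. Moreover, $\sigma$ makes $\OO$ a retract of the $\OO$-module $\Gamma'/\Gamma'\mathfrak n$. We may therefore use unknowns in $U$, unknowns in $\OO$, and equations which are linear in the latter, with coefficients polynomial in the former.

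In particular, for $u\neq1$ we can express the congruence $z\equiv xy\pmod{u-1}$ in $\OO$. It is equivalent to the existence of $u'\in U$ with
\begin{equation}\label{eq:product}
u'-1\equiv(u-1)x,\qquad (u'-1)y\equiv(u-1)z\pmod{(u-1)^2}.
\end{equation}
Indeed, one may take $u'=u^m$, where $m$ is an integer congruent to $x$ modulo $u-1$.

\begin{lemma}\label{lem:divisibility}
In this situation, let $\OO\subseteq\Z[1/N]$. Suppose that an expressible relation $C$ on $\Gamma'$ holds for all pairs $(v,v^m)$, and that $C(v,w)$ implies $\sigma(w)\in\Z[1/N]\sigma(v)$. Then the Diophantine Problem of $G$ is undecidable.
\end{lemma}

\begin{proof}
Fix $\mu\in U$ of infinite order and put $\OO_0=\Z[\mu^{\pm1}]$. Every element of $\OO_0$ has the form $m\mu^j+m'\mu^{-j}$ with $m,m',j\in\Z$. So two uses of $C$ give a condition $x\mid y$ which can be satisfied when $y\in\OO_0x$ and which implies $y\in\Z[1/N]x$.

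We can enforce $u\neq1$ as follows. Take a prime $r\equiv1\pmod{8N}$ and a quadratic non-residue $d$ modulo $r$. Require $u-1\mid w$ and $d+rw'\mid1-w$ for some $w,w'$. This is satisfiable when $1\neq u\in\langle\mu\rangle$. For $u=1$ it would make $d+rw'$ a unit of $\Z[1/N]$, whereas all units are squares modulo $r$.

Let $S$ consist of $\infty$ and the primes dividing $N$, and put $k=|S|+4$. To express $z=xy$, require some $u\neq1$ and $u'$ to satisfy \eqref{eq:product} and
\[
r_1\mid u-1,\qquad 1+iN\xi\mid u-1\qquad(\xi\in\{x,y,z\},\ 1\leq i\leq k),
\]
where $r_1\nmid N$ is a large fixed prime. For integers with $z=xy$, a suitable power $u$ of $\mu$ works.

For soundness, suppose that $\eta=xy-z\neq0$. Then $\eta$ is divisible in $\Z[1/N]$ by $r_1$ and by all the $1+iN\xi$. Let $\|\eta\|=\prod_{v\in S}|\eta|_v$ be its part prime to $N$. Choose $\xi=a/b\in\{x,y,z\}$, in lowest terms, with $h=\max(|a|,|b|)$ largest. Then $\|\eta\|\leq2h^3$. Any two of the forms $b+iNa$ are linearly independent. Hence, for each $v\in S$ and all but at most one $i$, we have $|b+iNa|_v\geq c\max(|a|_v,|b|_v)$, where $c$ denotes positive constants depending only on $N$. So at least four indices satisfy $\|b+iNa\|\geq ch$. The greatest common divisor of two of these integers is less than $k$, and therefore $\|\eta\|\geq ch^4$. Thus $h$ and $\|\eta\|$ are bounded in terms of $N$, which is impossible for large $r_1$. Apply Lemma~\ref{lem:H10}.
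\end{proof}

The last criterion concerns images which are Baumslag--Solitar groups $BS(1,q)$, with $q$ a prime power. Their Diophantine Problem is listed as open in \cite{CGL}, so we prove what we need.

\begin{lemma}\label{lem:BS}
In the same situation, if $U$ is generated by a power $q>1$ of a prime $p$, then the Diophantine Problem of $G$ is undecidable.
\end{lemma}

\begin{proof}
Code $m\in\Z$ by $q^m$ and put $[m]=q^m-1$. We can express addition, and also $m\mid m'$, which is equivalent to $[m]\mid[m']$ in $\OO=\Z[1/p]$. We can express $m\neq0$, since it holds exactly when $m\mid w$ and $5w'+2\mid1-w$ for some integers $w,w'$. By \eqref{eq:product}, we can then express the solvability of a polynomial congruence modulo $[m]$, for $m\neq0$.

Let $\Phi_d$ be the $d$-th cyclotomic polynomial. Let $T(m,m')$ say that $m'\neq0$, that $m\mid m'$, and that
\[
[qm]\,\Phi_{pq}(x)\equiv0\pmod{[qm']}
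\]
is solvable. This holds if $m'=p^jm\neq0$. Indeed, a prime $r$ dividing $[qm']/[qm]$ divides neither $p$ nor $[qm]$, so the order of $q$ modulo $r$ is divisible by $pq$; thus $\Phi_{pq}$ has a root modulo every power of $r$. Conversely, $T(m,m')$ implies that every prime $\ell$ dividing $m'$ divides $pm$. Otherwise $\Phi_\ell(q)$ would divide $[qm']/[qm]$, and hence $\Phi_{pq}(x)$. All its prime factors would then be $1$ modulo $pq$, whereas $\Phi_\ell(q)\equiv1+q\pmod{pq}$.

Put $b=p^3$. The powers of $b$ are the integers $X$ with $T(1,X)$ and $b-1\mid X-1$. For such powers $X>1$ and $X'$, we have
\[
X'=X^2\iff X\mid X'\ \text{ and }\ T(X-1,X'-X).
\]
For the implication from right to left, note that $X'/X-1$ is a non-zero multiple of $X-1$ with no new prime divisor, and use Zsigmondy's theorem. Finally, put $x_1=px+1$ and $z_1=p^2z+2px+1$. Then $z=x^2$ exactly when some power $X>1$ of $b$ satisfies
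\[
x_1\mid X-1,\qquad z_1\mid X-1,\qquad X^4-x_1\mid X^8-z_1.
\]
Indeed, these conditions make $x_1^2-z_1$ a multiple of $X^4-x_1$ of smaller absolute value. So squaring, and hence multiplication, is expressible.
\end{proof}

\section{Affine groups over function fields}\label{sec:5}

The aim of this section is Corollary~\ref{cor:metanilpotent}, which settles all virtually nilpotent-by-abelian images. We write $[E:F]_s$ for the separable degree of a finite field extension.

\begin{lemma}\label{lem:RH}
Let $F\subseteq E$ be function fields of one variable over an algebraically closed field $k$. Let $y,y'\in F^\times$ be multiplicatively independent modulo $k^\times$, and let $T$ be the set of their zeros and poles in $E$. Then $[E:F]_s\leq2g_E-2+|T|$.
\end{lemma}

\begin{proof}
A purely inseparable extension changes neither the genus nor the number of places concerned, so assume that $E/F$ is separable. The set $T_0$ of zeros and poles in $F$ has at least three elements, and $T$ is its preimage. The Riemann--Hurwitz formula gives $2g_E-2+|T|\geq[E:F](2g_F-2+|T_0|)$.
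\end{proof}

\begin{proposition}\label{prop:function}
Let $K_0$ be a global function field. Suppose that a subgroup of finite index in $G$ has a non-abelian image in $K_0\rtimes K_0^\times$ whose projection to $K_0^\times$ has torsion-free rank at least $2$. Then the Diophantine Problem of $G$ is undecidable.
\end{proposition}

\begin{proof}
Call the homomorphism $\rho$. Passing to a subgroup of finite index, we obtain an abelian interpreted quotient $\pi:G_*\to\Gamma$ which maps onto the torsion-free group $U\leq K_0^\times$ of multipliers. The group $\rho(R)$ is a non-zero finitely generated $\F_p[U]$-module of translations, where $p$ is the characteristic. Fix $0\neq a\in\rho(R)$, and let $\dv$ be given by Lemma~\ref{lem:multiples}.

If no two commuting elements of $G_*$ have independent multipliers, then Lemma~\ref{lem:collinear} applies to $\dv$, and we are done. So let $\widetilde t,\widetilde s\in G_*$ commute and have independent multipliers $t,s$. We may suppose that they are $n$-th powers. All intended values in $\Gamma$ will lie in $\pi\langle\widetilde t,\widetilde s\rangle$, and soundness will concern only images in $U$. We therefore denote unknowns by these images.

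Let $k=\overline{\F}_p$ and $K=K_0k$. For $y\in K$, let $h(y)$ be the degree of its pole divisor; this is a norm on $U$. Choose a finite set $S$ of places of $K$ such that $U$ consists of $S$-units and $a^{-1}\rho(R)$ consists of $S$-integers. By Lemma~\ref{lem:multiples},
\begin{equation}\label{eq:zeros}
v\dv w\ \Longrightarrow\ w^n=1\text{ at every zero of }v-1\text{ outside }S.
\end{equation}

\smallskip\noindent\emph{Step 1: Frobenius powers.}
Let $f\in\Z[T,T']$ lift the irreducible polynomial over $\F_p$ which vanishes at $(t,s)$. Let $d$ be the derived length of $R$, and let $x_0\in R$ lift $a$. Consider the system
\begin{equation}\label{eq:frobenius}
[x_i,\widetilde t\,]^{f(\widetilde u,\widetilde u')}
=y_i^{f(\widetilde t,\widetilde s)}\,z_i^{\,p}\,x_{i+1}\quad(0\leq i<d),
\qquad x_d=1.
\end{equation}
Here $\widetilde u,\widetilde u'$ are required to be $n$-th powers. The $y_i$ and $z_i$ are required to lie in $\mathcal E$ and to have the form $[g,\widetilde t\,]$, so that they lie in $R$. Applying $\rho$ to a solution gives $a\bigl((t-1)f(u,u')\bigr)^d=0$. Thus the multipliers of $\widetilde u,\widetilde u'$ satisfy $f(u,u')=0$.

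Conversely, let $X$ be a power of $p$, and put $\widetilde u=\widetilde t^{\,X}$ and $\widetilde u'=\widetilde s^{\,X}$. Write $f(T^X,T'^X)=\alpha f+p\beta$. Since $\widetilde t$ and $\widetilde s$ commute, each $R^{(i)}/R^{(i+1)}$ is a $\Z[T,T']$-module. Given $x_i\in R^{(i)}$, the choices $y_i=[x_i^\alpha,\widetilde t\,]$ and $z_i=[x_i^\beta,\widetilde t\,]$ therefore give $x_{i+1}\in R^{(i+1)}$. So \eqref{eq:frobenius} is solvable.

Let $(u,u')\in U\times U$ be a zero of $f$ other than $(1,1)$. Then $\F_p(u,u')\simeq\F_p(t,s)$, and $[K:k(u,u')]_s$ is bounded by Lemma~\ref{lem:RH}. So there is a finite set $\mathcal B\subseteq U\times U$ such that, in additive notation, every zero of $f$ in $U\times U$ is $p^j\mathbf b$ with $j\in\Z$ and $\mathbf b\in\mathcal B$. Choose a large power $q=p^e$ such that $\F_q$ contains the constants of $K_0$ and the $n$-th roots of unity, and such that $t,s\notin U^q$. Add the condition that $ut^{-1}$ and $u's^{-1}$ be $(q-1)$-th powers. If $j=ie+j_0$ with $|j_0|\leq e/2$, then $p^{j_0}\mathbf b\equiv(t,s)\pmod{q-1}$. After clearing denominators the difference has norm $O(\sqrt q)$, so it vanishes. Hence $(u,u')=(t^X,s^X)$ with $X=q^i$, and $i\geq0$ since $t\notin U^q$.

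From now on a \emph{power} means such an $X$, represented by $(t^X,s^X)$. We can and do require all powers to exceed a large fixed bound. The letter $c$ denotes positive constants independent of the unknowns.

\smallskip\noindent\emph{Step 2: comparison of powers.}
For $v\in U\setminus U^q$, the inseparable degree of $K/k(v)$ is bounded, because $U$ embeds in the group of divisors supported on $S$. Applying Lemma~\ref{lem:RH} to $v$ and $v-1$, we get
\begin{equation}\label{eq:many}
[K:k(v)]_s\geq h(v)/c,\qquad
\#\{\text{zeros of }v-1\text{ outside }S\}\geq h(v)/c-c.
\end{equation}
Let $X=q^i$ and $Y=q^j$. If $t^{X-1}\dv t^{Y-1}$, then \eqref{eq:zeros} and \eqref{eq:many} give $X\leq c\,q^{\gcd(i,j)}$, whence $i\mid j$. The converse is clear, so $i\mid j$ is expressible. Write $X\ll Y$ if $i\mid j$ and $i+1\mid j$. Every $X$ admits such a $Y$, and $X\ll Y$ implies $Y\geq X^4$.

\smallskip\noindent\emph{Step 3: squares of powers.}
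For powers $X=q^i$ and $X'=q^{i'}$, put $v=t^Xs$ and $v'=t^{X'}s^X$. We claim that $X'=X^2$ exactly when $i\mid i'$, $i+1\mid i'+2$, and there are powers $Y,Y'$ with
\[
X'\ll Y,\qquad t^Y/v\ \dv\ t^{Y'}/v'.
\]
If $X'=X^2$, take $Y'=XY$.

Conversely, the divisibilities give $i'=2i$ or $i'>i^2$, so it suffices to prove that $X'\leq cX^2$. By \eqref{eq:zeros} and \eqref{eq:many}, there is an $n$-th root of unity $\zeta$ such that, with $v''=\zeta v'$, the equalities $t^Y=v$ and $t^{Y'}=v''$ hold at $Y/c$ or more places outside $S$. Let $m,m'\in\F_q[T,Z]$ be the absolutely irreducible polynomials with $m(t,v)=m'(t,v'')=0$. Raise these two identities to the powers $Y'$ and $Y$ respectively. We find that, at each of those places, $m(v'',Z)$ and $m'(v,Z)$ have the common root $t^{YY'}$. Their degrees in $Z$ are at most $h(t)$, so their resultant is an element of $K$ of height at most $c\,h(v)h(v')\leq cX'^2$. It has too many zeros, and hence vanishes.

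So there is a common root $\xi$ in an extension $E=K(\xi)$ of degree at most $h(t)$. This gives isomorphisms
\[
k(v,\xi)\simeq k(t,v''),\qquad k(v'',\xi)\simeq k(t,v),
\]
which match the generators in the order shown. By the first, $k(v,\xi)$ has genus at most $g_K$, and $\xi$ has at most $|S|$ zeros and poles there. Also $[E:k(v,\xi)]\leq cX$. So $v''$ and $\xi$ have at most $cX$ zeros and poles in $E$. Castelnuovo's inequality \cite[Theorem~3.11.3]{Sti} states that $g_E\leq n_1g_1+n_2g_2+(n_1-1)(n_2-1)$ when $E$ is the compositum of subfields of genera $g_1,g_2$ and indices $n_1,n_2$. Applied to $K$ and $k(v,\xi)$, it gives $g_E\leq cX$. The second isomorphism and Lemma~\ref{lem:RH} now give $[E:k(v'',\xi)]_s\leq cX$, and therefore $[K:k(v')]_s\leq cX$. But $v'=(t^{X'/X}s)^X$, so this degree is at least $X'/(cX)$ by \eqref{eq:many}. The claim follows.

\smallskip\noindent\emph{Step 4: squares of integers.}
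Fix $M\equiv0$ and $M_0\equiv1\pmod q$, with $M_0$ large and $M$ much larger. For $w,z\in U$ put
\[
w_1=w^Mt^{M_0},\qquad z_1=z^{M^2}w^{2MM_0}t^{M_0^2}.
\]
Neither lies in $U^q$, and $h(w_1)$ exceeds any prescribed constant. Require powers $X\ll Y$ with
\[
w_1\dv t^{X-1},\qquad z_1\dv t^{X-1},\qquad t^Y/w_1\ \dv\ t^{Y^2}/z_1.
\]
If $w=t^x$ and $z=t^{x^2}$ with $x\in\Z$, this is satisfied by any $X\ll Y$ with $(Mx+M_0)^2\mid X-1$.

Conversely, the first two conditions give $h(w_1),h(z_1)\leq cX$. By the third there is an $n$-th root of unity $\zeta$ such that $t^Y=w_1$ and $w_1^Y=\zeta z_1$ at $Y/c$ or more places outside $S$. Let $m$ be the irreducible polynomial with $m(t,w_1)=0$. Then $m(w_1,\zeta z_1)$ vanishes at these places and has height at most $cX^2$, so it is zero. Thus $k(w_1,\zeta z_1)\simeq k(t,w_1)$. If $t$ and $w_1$ were independent, Lemma~\ref{lem:RH} would bound $[K:k(w_1)]_s$ by $h(t)(2g_K-2+|S|)$. This contradicts \eqref{eq:many} and the choice of $M$ and $M_0$.

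Hence $w_1=t^{x_1}$ in $U\otimes\Q$, with $x_1\in\frac1N\Z$, where $N$ is the order of the torsion subgroup of $U/\langle t\rangle$. The function $(t^{N^2x_1^2}z_1^{-N^2})^n$ equals $1$ at the same places and has height at most $cX^2$, so it is $1$. Therefore $w=t^x$ and $z=t^{x^2}$ for some $x\in\frac1N\Z$. Lemma~\ref{lem:H10} completes the proof.
\end{proof}

\begin{corollary}\label{cor:metanilpotent}
Let $G$ be finitely presented, with decidable Diophantine Problem. Then every virtually nilpotent-by-abelian virtual image $H$ of $G$ is virtually metabelian of finite rank.
\end{corollary}

\begin{proof}
Suppose first that $H$ is metabelian of infinite rank. The finitely generated $\Z[H/H']$-module $H'$ has in its support a prime whose quotient ring has infinite rank. So its support also contains a prime whose residue field is a global function field $K_0$, and there is a non-zero module homomorphism $H'\to K_0$. The multiplier group $U$ generates $K_0$, so it is infinite and $H^2(H/H',K_0)=0$. Hence the homomorphism extends to $H\to K_0\rtimes K_0^\times$. By Proposition~\ref{prop:function}, $U$ has torsion-free rank $1$. A subgroup of finite index in the image is then $A\rtimes\langle t\rangle$, with $A$ a non-zero free $\F_p[t^{\pm1}]$-module. This maps onto $C_p\wr\Z$, which is not finitely presented, contrary to Theorem~\ref{thm:BS}(i).

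In general, let $H_0$ have finite index in $H$, with $H_0'$ nilpotent. We have shown that $H_0'/H_0''$ has finite rank. So do all the lower central factors of $H_0'$, and hence so does $H$. Let $F$ be the finite residual of $H$. By Proposition~\ref{prop:nilpotent}, $H/F$ is virtually metabelian, and therefore finitely presented. So $F$ is the normal closure of a finite set. As it is divisible and is an ascending union of finite characteristic subgroups, $F=1$.
\end{proof}

\section{The structure of a minimal counterexample}\label{sec:6}

We now show that a counterexample to the Main Theorem involves a torsion-free module over the group ring of a torsion-free abelian group. The bases $X$ in Theorem~\ref{thm:BS}(ii) need not have finitely presented metabelian images, and the following lemma compensates for this.

\begin{lemma}\label{lem:base}
Let $A\leq M$ be normal subgroups of a group $H$, with $A$ abelian and $V=M/A$ torsion-free abelian of finite rank. Let $X\leq H$ be finitely generated, and suppose that the image of $X\cap M$ has full rank in $V$. There are a finitely generated $\Z X$-submodule $A_X$ of $A\cap X$ and a lattice $\Lambda_1$ of $V$ such that each $b\in A\cap X$ is fixed modulo $A_X$ by an intersection of finitely many $X$-conjugates of $\Lambda_1$.
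\end{lemma}

\begin{proof}
Let $x_1,\ldots,x_r\in X\cap M$ map to a basis of a lattice $\Lambda$. Choose $m$ such that $\Lambda_1=\Lambda^m$ satisfies $\Lambda_1^g\leq\Lambda$ for all $g$ in a finite symmetric generating set of $X$. Write $(x_i^m)^g\equiv w_{i,g}\pmod A$, with $w_{i,g}$ a word in $x_1,\ldots,x_r$. Let $A_X$ be the normal closure in $X$ of the elements $[x_i,x_j]$ and $(x_i^m)^gw_{i,g}^{-1}$. There is then a homomorphic section $\omega:\Lambda\to X/A_X$ with $\omega(v)^g=\omega(v^g)$ for all $v\in\Lambda_1$ and all generators $g$. Write $b=g_1\cdots g_k$. If $v^{g_1\cdots g_j}\in\Lambda_1$ for $0\leq j<k$, then $\omega(v)^b=\omega(v^b)=\omega(v)$.
\end{proof}

\begin{proposition}\label{prop:structure}
Suppose that $G$ is a counterexample to the Main Theorem. Then some virtual image $H$ has normal subgroups $A\leq M$ such that\textup:
\begin{enumerate}[label=\textup{(\roman*)}]
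\item $H/A$ is torsion-free of finite rank, and $H/M$ and $V=M/A$ are abelian\textup;
\item $H$ acts through an infinite group on each composition factor of $V\otimes\Q$\textup;
\item $A$ is abelian, non-zero and finitely generated as a $\Z H$-module\textup;
\item the image $\widetilde V$ of $V$ in $\operatorname{Aut}A$ is non-trivial and torsion-free, and $A$ is a torsion-free $k[\widetilde V]$-module, where $k=\Z$ or $k=\F_p$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:BS}(i) and Zorn's lemma, $G$ has a quotient $H$ which is not virtually metabelian of finite rank, although all its proper quotients are. By Corollary~\ref{cor:metanilpotent}, $H$ is not virtually nilpotent-by-abelian.

\smallskip\noindent\emph{Step 1: choice of $A$.}
Let $A\neq1$ be an abelian normal subgroup of $H$. Among the normal subgroups $H_0\geq A$ of finite index with $H_0/A$ torsion-free metabelian, take one for which the abelianization of $H_0/A$ has largest torsion-free rank. Put $M=H_0'A$ and $V=M/A$. Suppose that a subgroup of finite index acted trivially on a composition factor of $V\otimes\Q$. Since $H_0/M$ is abelian, it would act trivially on a non-zero quotient. Modulo $A$, it would then have a nilpotent image of Hirsch length greater than that of $H_0/M$. That image is virtually abelian by Proposition~\ref{prop:nilpotent}, contrary to maximality. So (ii) holds.

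The Krull dimension of $\Z\Lambda/\Ann(b)$, for $0\neq b\in A$, does not depend on the lattice $\Lambda$ of $V$. Choose $a$ for which it is least and $P=\Ann_{\Z\Lambda}(a)$ is prime. Replace $A$ by the normal closure of $a$, and choose $H_0$ again inside the old one. By (ii), the new $V$ maps onto a subgroup of full rank in the old $V$, through which it acts. So $a$ retains both properties.

Call two prime ideals, in the group rings of two lattices, equivalent if they have the same contraction to some smaller lattice, and call an equivalence class a \emph{germ}. For a germ $\gamma$ conjugate to that of $P$, let $A_\gamma$ consist of the elements of $A$ annihilated by some member of $\gamma$. It is a $\Z V$-submodule. By the minimality of the dimension, a non-zero element annihilated by a member of $\gamma$ has exactly that member as its annihilator. Distinct primes of equal dimension are incomparable, so $A=\bigoplus_\gamma A_\gamma$. Moreover, $A$ is torsion-free or has prime exponent $p$. Put
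\[
V_0=\{v\in V:v^m-1\in P\text{ for some }m\geq1\}.
\]

\smallskip\noindent\emph{Step 2: the germ $\gamma$ of $P$ has finitely many conjugates.}
This is clear if $V_0=V$. Otherwise no non-zero element of $A$ is fixed by a lattice. If the orbit were infinite, some epimorphism $\chi:H_0\to\Z$ would vanish on the stabilizer of $\gamma$, since that stabilizer contains $M$. Let $\pi_j$ be the projection of $A$ onto the sum of the $A_{\gamma g}$ with $g\in H_0$ and $\chi(g)=j$. It commutes with $\Ker\chi$. Take $X,t$ from Theorem~\ref{thm:BS}(ii), and $A_X$ from Lemma~\ref{lem:base}. For large $|j|$ we have $\pi_j(A_X)=0$. Each element of $\pi_j(A\cap X)$ is then fixed by a lattice, and so is zero. But $at^j\in X$ for all large $j$, a contradiction.

Replace $H$ by the subgroup of $H_0$ fixing all these germs, and factor out all summands other than $A_\gamma$. This subgroup is a subdirect product of finitely many copies of the new group. So the new $H$ is still not virtually nilpotent-by-abelian. Now (i)--(iii) hold, $A=A_\gamma$, and $\gamma$ and $V_0$ are $H$-invariant. After passing to another subgroup of finite index containing $M$, we may assume that the image of $H$ in $\operatorname{GL}(V\otimes\Q)$ is Zariski connected. Every subspace with finite orbit is then invariant.

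\smallskip\noindent\emph{Step 3: $V_0$ acts on $A$ through a finite group.}
The stabilizer $S(b)$ of $b\in A$ in $V_0$ has full rank. Fix a prime $\ell$. Write $V_0\otimes\Q_\ell=\bigoplus_\nu E_\nu$, where $\nu:H\to\Q$ is a homomorphism and the eigenvalues of each $g\in H$ on $E_\nu$ have valuation $\nu(g)$. We claim that $E_\nu\subseteq S(b)_\ell$ whenever $\nu\neq0$.

Let $E_\nu\neq0$. Take $X,t$ for the epimorphism onto $\Z$ proportional to $\nu$, and take $A_X,\Lambda_1$ from Lemma~\ref{lem:base}. The group $X$ acts on $E_\nu$ as a finitely generated abelian group with unit eigenvalues, so it preserves a compact open subgroup $\Omega$. The intersection of $V_0$ with the image of $X\cap M$ is a finitely generated $\Z X$-module of full rank, and $t$ maps it into itself. Its projection to $E_\nu$ is thus bounded and non-zero, which forces $\nu(t)>0$.

Scale $\Omega$ so that it lies in $(\Lambda_1\cap V_0)_\ell$ and in $S(c)_\ell$ for each of finitely many generators $c$ of $A_X$. It then lies in $S(c)_\ell$ for all $c\in A_X$. Let $b\in A\cap X$. By Lemma~\ref{lem:base}, $b$ is fixed modulo $A_X$ by a lattice $S'$ of $V_0$ with $\Omega\subseteq S'_\ell$. The orbit of $b$ under $S'$ is finite. Hence
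\[
S''=S'\cap\bigcap_{v\in S'}S\bigl(b(v-1)\bigr)
\]
is a finite intersection, and $\Omega\subseteq S''_\ell$. For $v\in S''$ we have $b(v-1)^2=0$, so $b(v^m-1)=mb(v-1)$ for all $m$. Thus $v$ fixes $b$ if $A$ is torsion-free, and $v^p$ fixes $b$ if $A$ has exponent $p$. In either case $\ell\Omega\subseteq S(b)_\ell$. For arbitrary $b\in A$ we have $bt^j\in X$, and so $\ell\Omega t^{-j}\subseteq S(b)_\ell$, for all large $j$. These subgroups exhaust $E_\nu$, proving the claim.

As $V_0$ is a finitely generated $\Z H$-module, its projection to $E_0$ is bounded. So every primary component of the minimax torsion group $V_0/S(b)$ is finite, and this group is finite. Since $A$ is finitely generated, some $V_0^m$ acts trivially on it. In particular $V_0\neq V$. Otherwise $C_M(A)$ would be nilpotent and of finite index in $M$, and $H$ would be virtually nilpotent-by-abelian.

\smallskip\noindent\emph{Step 4: algebraic independence.}
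Shrinking $\Lambda$, we may assume that $\overline\Lambda=\Lambda/(\Lambda\cap V_0)$ embeds in the multiplicative group of the field of fractions $F$ of $\Z\Lambda/P$. No non-trivial $w\in\overline\Lambda$ is algebraic over the prime field. In characteristic $p$, it would be a root of unity. In characteristic $0$, the invariance of $\gamma$ would make each $w^g$ equal in $\overline\Q^{\times}\otimes\Q$ to a Galois conjugate of $w$. So $w$ would have a finite orbit, contrary to (ii).

We claim that a basis of $\overline\Lambda$ is algebraically independent. Otherwise let $W$ be a minimal invariant subspace of $(V/V_0)\otimes\Q$ such that a basis of $\Lambda_W=W\cap\overline\Lambda$ is algebraically dependent. Let $\mathcal X$ be a geometric component of the variety defined by $P$ in the torus with character group $\Lambda_W$. Let $T\subseteq\operatorname{Hom}(W,\mathbb R)$ be its tropical variety, which consists of the restrictions of the real valuations of $F$ trivial on the prime field. It depends only on $\gamma$, so it is invariant. By \cite[Theorem~3.3.5]{MS}, $T$ is the support of a rational fan which is pure of dimension $\dim\mathcal X<\dim W$ and is connected through codimension one. The spans $L$ of its maximal cones form a finite invariant set, so each is invariant.

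Let $W'$ be a maximal proper invariant subspace of $W$. By minimality, $T$ maps onto $\operatorname{Hom}(W',\mathbb R)$. So some $L$ satisfies $L^\perp\cap W'=0$, and then $L^\perp\simeq W/W'$ is irreducible. We cannot have $T\subseteq L$, since the elements of $L^\perp\cap\Lambda_W$ would be algebraic. By connectivity, some other span $L'$ meets $L$ in codimension one. Then $L^\perp\cap L'^\perp$ is an invariant hyperplane of $L^\perp$, so $\dim L^\perp=1$. Thus $\mathcal X$ is a hypersurface $f=0$, and $\dim W\geq2$.

Let $\Delta$ be the Newton polytope of $f$. For a sublattice $\Lambda'$ of $\Lambda_W$, pull back the equation of the image of $\mathcal X$ under the corresponding isogeny. The result is the product of the distinct translates of $f$ by the kernel, raised to a power of $p$; here we put $p=1$ in characteristic $0$. So its Newton polytope is $m(\Lambda')\Delta$, up to translation, for a positive integer $m(\Lambda')$. The geometric components are Galois conjugate and have the same polytope. Hence the invariance of $\gamma$ gives, for each $g\in H$ and sufficiently small $\Lambda'$,
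\begin{equation}\label{eq:newton}
m(\Lambda')\,\Delta g=m(\Lambda'g)\,\Delta\qquad\text{up to translation}.
\end{equation}
The span of $\Delta-\Delta$ is therefore invariant, and it is all of $W$ by minimality. The group $H$ permutes the vertices of $\Delta-\Delta$ up to a common positive factor. So a subgroup $H_1$ of finite index acts on $W$ by positive rational scalars $\lambda(g)$. Since $\Delta-\Delta$ spans $W$, the stabilizer of $\mathcal X$ in the torus is finite. Thus $m(\Lambda')$ differs from $|\Lambda_W:\Lambda'|$ by a power of $p$ and a divisor of the order of this stabilizer. By \eqref{eq:newton}, the numbers $\lambda(g)^{\dim W-1}$ lie in finitely many cosets of $p^\Z$. As they form a group, $\lambda(H_1)\subseteq p^\Z$.

By (ii), $\lambda$ is non-trivial, so $p$ is prime. It occurs on a one-dimensional quotient of $V\otimes\Q$, because $H/M$ is abelian. Also by (ii), the derived subgroup of any subgroup of finite index has full rank in $V$. So Lemma~\ref{lem:BS} applies to an interpreted quotient associated with $H_1A/A$. This contradiction proves the claim.

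\smallskip

Let $m$ be the order of the image of $V_0$ in $\operatorname{Aut}A$. Replace $M$ by the preimage of $V^m$, and $H$ by a subgroup of finite index which contains the new $M$ and is abelian modulo it. Then $\widetilde V$ is torsion-free and non-trivial. By Step 4, each non-zero $b\in A$ has zero annihilator in the group ring over $k$ of some lattice of $\widetilde V$. The domain $k[\widetilde V]$ is integral over that ring, and (iv) follows.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:7}

Suppose that $G$ is a counterexample. Take $H$, $M$, $A$ and $\widetilde V$ from Proposition~\ref{prop:structure}, let $\rho$ be the homomorphism onto $H$, and put $D=k[\widetilde V]$. Let $\pi:G_*\to\Gamma$ be an interpreted quotient associated with $H/A$, so that $\rho(R)\leq A$. The group $A/\rho(R)$ has finite rank, whereas $A$ contains a copy of $D$. So we can choose $0\neq a\in\rho(R)$. Let $\dv$ be the relation of Lemma~\ref{lem:multiples}.

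We first show that $A$ becomes free after inverting the conjugates of one element of $D$. Let $a_1,\ldots,a_d$ generate $A$, and let $g_1,\ldots,g_l$ generate $H/M$ as a monoid. Order the elements $a_ig^\alpha$, with $\alpha\in\mathbb N^l$, first by $i$ and then by a monomial order. Put
\[
I_{i,\alpha}=\Bigl\{\phi\in D:a_i\phi g^\alpha\in\sum_{(j,\beta)<(i,\alpha)}a_jDg^\beta\Bigr\}.
\]
These ideals increase with $\alpha$ in the coordinatewise order. By Dickson's lemma, one element $\phi\neq0$ lies in all the non-zero ones. Let $D_\phi$ be obtained by inverting all $H$-conjugates of $\phi$. Then $A\otimes_DD_\phi$ is free on the $a_ig^\alpha$ with $I_{i,\alpha}=0$. As $A$ is torsion-free, some coordinate of $a$ is non-zero, and we may replace $\phi$ by a multiple to make it a unit. Let $\sigma:\Gamma'\to\widetilde V$ be the natural map. Lemma~\ref{lem:multiples} now gives, for $v,w\in\Gamma'$,
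\begin{equation}\label{eq:divides}
v\dv w\ \Longrightarrow\ \sigma(v)-1\ \text{ divides }\ \sigma(w)^n-1\ \text{ in }D_\phi.
\end{equation}

Let $r$ be a large prime, let $j\geq1$, and let $L$ be an isolated subgroup of rank one in $\widetilde V$. Since $\widetilde V$ is minimax, $L/L^{r^j}$ is cyclic of order $r^j$. Map it faithfully to roots of unity over $k$, and let $\mathfrak q$ be the ideal of $D$ generated by the kernel of the resulting map on $k[L]$. The ring $D/\mathfrak q$ is a twisted group ring of the torsion-free abelian group $\widetilde V/L$ over a domain. So $\mathfrak q$ is prime, and for $x\in\widetilde V$ we have $x-1\in\mathfrak q$ exactly when $x\in L^{r^j}$.

If $r$ is large enough, no such $\mathfrak q$ contains $\phi$. Indeed, if $\phi\in\mathfrak q$, the part of $\phi$ supported on each coset of $L$ vanishes modulo $\mathfrak q$. So $L$ contains a quotient of two distinct elements of the support, which leaves finitely many possibilities for $L$. For each of them, a fixed non-zero Laurent polynomial would have a root of order $r^j$, and this bounds $r$. The family of ideals $\mathfrak q$ with given $r$ is $H$-invariant, so none of them contains a conjugate of $\phi$. By \eqref{eq:divides}, for all sufficiently large primes $r$, all $j\geq1$ and all $L$,
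\begin{equation}\label{eq:final}
v\dv w\ \text{ and }\ \sigma(v)\in L^{r^j}\ \Longrightarrow\ \sigma(w)^n\in L^{r^j}.
\end{equation}

By Proposition~\ref{prop:structure}(ii), $\sigma(\Gamma')$ has full rank in $\widetilde V$. Suppose that this rank is at least $2$, and fix one large prime $r$. If $v^r\dv w^r$ and $\sigma(v)\neq1$, then \eqref{eq:final} puts $\sigma(w)$ in the isolator of $\langle\sigma(v)\rangle$. So the relation $v^r\dv w^r$ satisfies the hypotheses of Lemma~\ref{lem:collinear}.

Suppose instead that the rank is $1$, and regard $\widetilde V$ as an additive subgroup of $\Q$. By Proposition~\ref{prop:structure}(ii), $\Gamma$ acts on it through an infinite group of rational numbers. By \eqref{eq:final}, there is $N$ such that $v\dv w$ implies $\sigma(w)\in\Z[1/N]\sigma(v)$. So Lemma~\ref{lem:divisibility} applies.

In both cases the Diophantine Problem of $G$ is undecidable, a contradiction. Hence $G$ is virtually metabelian of finite rank. It is residually finite by Hall's theorem, and linear over $\Q$ by Theorem~\ref{thm:minimax}(ii). \qed

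\end{document}
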